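\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Hyp}[equation]{Hypothesis}
\newtheorem{Con}[equation]{Construction}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Exas}[equation]{Examples}
\newtheorem{Rem}[equation]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Asc}{Asc}
\DeclareMathOperator{\wt}{wt}
\newcommand{\unit}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
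\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title{Deligne categories for generic tensors via minimal cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero, we embed the free rigid tensor category on a form of any degree as a full subcategory of a pretannakian category. We do the same for every finite family of tensors that cannot be contracted to a scalar, and we discuss examples.
\end{abstract}

\maketitle

\section{Introduction}

Quadratic forms have always had it easy. A general one has an orthogonal group of symmetries, Brauer's diagrams list its invariants, and Deligne~\cite{Del} turned these diagrams into a semisimple tensor category in which the number of variables is any scalar that is not an integer. A general form of higher degree has only finitely many symmetries, and far too many invariants. Things improve in infinitely many variables, where Snowden~\cite{Sno} and Harman and Snowden~\cite{HSu} found a representation theory for such forms which resembles the stable theory of the classical groups. Their categories are abelian but not rigid. Meanwhile, the supply of rigid abelian examples has kept growing. It now includes abelian envelopes of Deligne's categories~\cite{EHS}, Knop's categories of relations and their envelopes~\cite{Kno,FG,FLP,FM}, and categories built from oligomorphic groups~\cite{HSo,CS}. One is left to wonder whether a generic form of degree~$d$ has a Deligne category too. We know of no answer in the literature for any $d\ge3$. Corollary~\ref{Cor:forms} gives one in all degrees:

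\begin{Thm}\label{Thm:intro-forms}
Let $k$ be an algebraically closed field of characteristic zero, let $d\ge1$ and let $t\in k$. There is a pretannakian category over~$k$ with an object~$V$ of dimension~$t$ and a symmetric form $f\colon V^{\otimes d}\to\unit$, such that for all $m,n\ge0$ the space
\[
\Hom(V^{\otimes m}\otimes V^{*\otimes n},\unit)
\]
has the following basis: contract each factor $V^*$ with a factor~$V$, partition the remaining factors into blocks of size~$d$, and apply $f$ to each block.
\end{Thm}

Linear independence is cheap, since the Fermat form in Deligne's category for the symmetric group already has it. The content of the theorem is that there are no other invariants. For even degree $d=2e$ this has an awkward consequence. The catalecticant $\Sym^eV\to\Sym^eV^*$ is its own transpose, and its inverse would be a new invariant. So it must have both a kernel and a cokernel, although it is invertible for a general form on a finite-dimensional space. Its image has to be invented, together with all the morphisms that involve it.

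The same difficulty arises for any system of tensors, whenever two copies of a diagram are glued back to back. We solve it in general. A \emph{signature} is a finite list of tensor types, with prescribed permutation symmetries. It is \emph{positive} if no non-empty collection of these tensors can be contracted to a scalar. A model of the signature is \emph{generic} if the contraction diagrams form a basis of its invariants. Precise definitions are in Section~\ref{sec:background}. Corollary~\ref{Cor:iff} reads:

\begin{Thm}\label{Thm:intro-general}
Every positive signature has a generic model in a pretannakian category over~$k$, with arbitrarily prescribed dimensions. Conversely, if every tensor has at least two legs and there is a generic model in a pretannakian category, then the signature is positive.
\end{Thm}

The proof starts from a familiar principle about tensor networks: a network factors through its minimal cut, and one expects that cut to govern its rank; see~\cite{CFSSM}. The catalecticant has two competing minimal cuts, one on each side of the vertex. We call the part of a network between its two extreme minimal cuts a \emph{tie}, and we adjoin every tie as a new object, to serve as an image. Ties overlap, so morphisms are composed by amalgamation. The enlarged category has a unique factorization property for any number of terminals (Corollary~\ref{Cor:factor}). The case of two terminals gives a t-structure on its homotopy category. The case of three terminals makes that t-structure compatible with the tensor product (Theorem~\ref{Thm:main}).

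The last step follows a known pattern. Triangular categories come from Sam and Snowden~\cite{SS} and semi-infinite Ringel duality from Brundan and Stroppel~\cite{BS}. The closest earlier work is that of Flake and Gruber~\cite{FG}, who use a monoidal Ringel duality to realize suitable triangular categories as tilting objects in abelian tensor categories; see also~\cite{CS}. Our contribution is the category of ties, which repairs the failure of triangularity, and its factorization theorem. We give a direct proof of the last step in the form that we need.

In Section~\ref{sec:examples} we look more closely at forms:

\begin{Thm}\label{Thm:intro-examples}
For $d\ge3$, the category constructed for Theorem~\ref{Thm:intro-forms} has the following properties.
\begin{enumerate}[\rm(a)]
\item The object $V$ is simple.
\item The infinitesimal stabilizer of $f$ in $V\otimes V^*$ is zero.
\item For even $d$, the image of the catalecticant is a simple self-dual object of dimension zero.
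\end{enumerate}
\end{Thm}

Our results have limits. We use characteristic zero in an essential way. We allow symmetries given by permutation groups, but not arbitrary Schur functors. We also claim no universal property for the abelian categories that we construct.

\section{Background and notation}\label{sec:background}

\begin{Hyp}
The field $k$ is algebraically closed of characteristic zero. A \emph{tensor category} is an essentially small $k$-linear rigid symmetric monoidal category with $\End(\unit)=k$. It is \emph{pretannakian} if it is abelian, with finite-dimensional Hom spaces and objects of finite length. We write $V^+=V$ and $V^-=V^*$.
\end{Hyp}

\begin{Def}
A \emph{signature} $\Sigma$ consists of a finite set of \emph{letters} and a finite set of \emph{symbols}. A symbol $\tau$ has a finite set of \emph{legs}, each carrying a letter and a sign. It also has a group $H_\tau$ of permutations of its legs, preserving letters and signs. A \emph{model} of $\Sigma$ in a tensor category consists of an object $V_a$ for each letter~$a$ and an $H_\tau$-invariant morphism
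\[
f_\tau\colon\bigotimes_{\text{legs of }\tau}V_a^{\pm}\longrightarrow\unit
\]
for each symbol~$\tau$. We call $\Sigma$ \emph{positive} if there are integers $\wt(a)$ such that $\wt(\tau):=\sum_{\text{legs of }\tau}\pm\wt(a)$ is positive for every~$\tau$.
\end{Def}

\begin{Exas}
Any finite family of multilinear forms on one object gives a positive signature. So does a multiplication $V\otimes V\to V$, commutative or not. A multiplication together with a comultiplication does not.
\end{Exas}

\begin{Def}\label{Def:network}
A \emph{network} $N$ consists of finite sets of \emph{vertices} and \emph{wires}. A wire $e$ carries a letter and has two \emph{ends} $e^+$ and~$e^-$. A vertex $p$ carries a symbol $\tau$ and an $H_\tau$-orbit of injections from the legs of $\tau$ to the set of ends, preserving letters and signs. The ends in the image are \emph{attached} to~$p$. No end may be attached to two vertices, and an end attached to none is \emph{free}.

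The \emph{nodes} of $N$ are its vertices and its free ends. Every end sits at one node, so $N$ is a graph on its nodes whose edges are the wires.

A \emph{homomorphism} of networks maps vertices to vertices and wires to wires, respecting letters, symbols and orbits of injections. It maps the ends attached to $p$ bijectively to those attached to the image of~$p$. It need not be injective, and it may send a free end to an attached one.
\end{Def}

\begin{Rem}\label{Rem:free}
Regard a free end $e^-$ with letter $a$ as an input~$V_a$, and a free end $e^+$ as an input~$V_a^*$. In a model, a network with ordered free ends evaluates to a morphism from a tensor product of objects $V_a^\pm$ to~$\unit$. Call a network \emph{open} if each connected component has a free end. The model is \emph{generic} if, for each such tensor product, the isomorphism classes of open networks with these ordered free ends evaluate to a basis of the morphisms to~$\unit$.

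For positive $\Sigma$ all networks are open, by Lemma~\ref{Lem:finite}. Fix scalars $t=(t_a)$. Networks then span the morphisms of a tensor category $\cP(\Sigma,t)$, in which a closed circle with letter $a$ is replaced by~$t_a$. This is the free tensor category on a model with $\dim V_a=t_a$; compare~\cite{MMS}. Such a model is generic exactly when the associated functor out of $\cP(\Sigma,t)$ is fully faithful.
\end{Rem}

\begin{Lem}\label{Lem:finite}
Suppose that $\Sigma$ is positive.
\begin{enumerate}[\rm(a)]
\item For each $n$ there are finitely many networks with $n$ free ends, up to isomorphism.
\item For every non-empty set $T$ of vertices of a network, some wire has exactly one end in~$T$.
\end{enumerate}
\end{Lem}

\begin{proof}
Give an end $e^\pm$ with letter $a$ the weight $\pm\wt(a)$. The weights of all ends sum to zero, and each vertex contributes at least~$1$. So the number of vertices is at most $n\max_a|\wt(a)|$, which proves~(a). If (b) failed, then $T$ and its wires would form a network with $n=0$ and at least one vertex.
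\end{proof}

\begin{Not}\label{Not:cuts}
For a set $A$ of nodes of $N$, let $w(A)=w_N(A)$ be the number of wires with exactly one end in~$A$. We say that these wires \emph{leave}~$A$. The function $w$ is unchanged by complementation. One checks, one wire at a time, that
\begin{align}
w(A\cap B)+w(A\cup B)&\le w(A)+w(B),\label{eq:sub}\\
w(A\setminus B)+w(B\setminus A)&\le w(A)+w(B).\label{eq:posi}
\end{align}
Let $I$ be a set of free ends. An \emph{$I$-cut} is a set of nodes whose free ends are exactly those in~$I$. It is \emph{cheapest} if it minimizes $w$ among $I$-cuts. By~\eqref{eq:sub}, cheapest $I$-cuts are closed under union and intersection, a classical fact~\cite{PQ}. So there is a smallest one $A^-(I)$ and a largest one $A^+(I)$. If $I^c$ denotes the set of remaining free ends, then $A^+(I)$ is the complement of $A^-(I^c)$.
\end{Not}

Our t-structure comes from the following result of Bezrukavnikov, which is proved by gluing. See \cite[Propositions 1 and~2]{Bez03} and \cite[\S2.1]{Bez06}. We write $\Hom^n(X,Y)=\Hom(X,Y[n])$ and $\Hom^\bullet=\bigoplus_n\Hom^n$.

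\begin{Prop}\label{Prop:Bez}
Let $\cK$ be a $k$-linear triangulated category in which all spaces $\Hom^\bullet(X,Y)$ are finite-dimensional. Let $\Delta_i\to\nabla_i$, for $i=0,1,2,\ldots$, be morphisms such that:
\begin{enumerate}[\rm(i)]
\item The $\nabla_i$ generate $\cK$ as a triangulated category.
\item $\Hom^\bullet(\nabla_i,\nabla_i)=k$, and $\Hom^\bullet(\nabla_i,\nabla_j)=0=\Hom^\bullet(\Delta_j,\nabla_i)$ for $i<j$.
\item The cone of $\Delta_i\to\nabla_i$ lies in the triangulated subcategory generated by the $\nabla_j$ with $j<i$.
\end{enumerate}
Then $\cK$ has a bounded t-structure with
\begin{align*}
\cK^{\le0}&=\{X\mid \Hom^n(X,\nabla_i)=0\text{ for all $i$ and all }n<0\},\\
\cK^{\ge0}&=\{X\mid \Hom^n(\Delta_i,X)=0\text{ for all $i$ and all }n<0\}.
\end{align*}
We have $\Delta_i\in\cK^{\le0}$ and $\nabla_i\in\cK^{\ge0}$. Every object of the heart has finite length. The images of the maps $H^0(\Delta_i)\to H^0(\nabla_i)$ form a complete and irredundant list of its simple objects.
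\end{Prop}

\section{Ties and waists}\label{sec:ties}

From now until Theorem~\ref{Thm:main}, we fix a positive signature $\Sigma$ and scalars $t=(t_a)$.

\begin{Def}
A \emph{tie} is a network $C$ whose free ends are partitioned into two sets $L(C)$ and $R(C)$ of the same cardinality~$n$, in such a way that $w(A)\ge n$ for every $L(C)$-cut~$A$. We call $n$ the \emph{width} of~$C$. If $C$ has $v$ vertices, its \emph{height} is the pair $h(C)=(n,-v)$, and heights are ordered lexicographically. The \emph{dual} tie $C^*$ is obtained by exchanging $L(C)$ and~$R(C)$.
\end{Def}

\begin{Rem}\label{Rem:ties}
Disjoint unions of ties are ties. By Lemma~\ref{Lem:finite}, only finitely many isomorphism classes of ties lie below a given height.

Both $L(C)$ and the complement of $R(C)$ are $L(C)$-cuts. Hence no wire joins two ends in $L(C)$, or two ends in~$R(C)$. In particular, every wire has an end which is attached or lies in~$L(C)$.

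For a set $Z$ of vertices of $C$, let $r(Z)$ count the wires joining $Z$ to $R(C)$, and let $b(Z)$ count the other wires leaving~$Z$. The complement of $Z\cup R(C)$ is left by $n-r(Z)+b(Z)$ wires. Therefore
\begin{equation}\label{eq:rb}
r(Z)\le b(Z).
\end{equation}
\end{Rem}

\begin{Def}
A \emph{diagram} from a tie $C$ to a tie $C'$ is a network $N$ with homomorphisms $m\colon C\to N$ and $m'\colon C'\to N$ which induce a bijection from $L(C)\sqcup R(C')$ to the free ends of~$N$. Diagrams are taken up to isomorphisms of $N$ that commute with $m$ and~$m'$.
\end{Def}

Describing string diagrams by cospans of hypergraphs is standard; see for instance~\cite{BGKSZ}. Here the boundary objects have vertices of their own, and their images may overlap. This calls for a transversality condition.

\begin{Con}
Let $N$ be a diagram from $C$ to $C'$, and $N'$ one from $C'$ to~$C''$. Their \emph{gluing graph} has one point for each vertex or wire of $N\sqcup N'$. It has one link for each vertex or wire of~$C'$, joining its two images. We call its connected components \emph{classes}. A class is \emph{bare} if it consists of wires with no attached end. A \emph{loop} is a bare class which is not a tree. The gluing is \emph{transverse} if every class which is not bare is a tree.
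\end{Con}

\begin{Lem}\label{Lem:glue}
In a transverse gluing, the loops contain no image of a wire of $C$ or~$C''$. The other classes are the vertices and wires of a diagram $N''$ from $C$ to~$C''$.
\end{Lem}

\begin{proof}
Form the same kind of graph on the attached ends. It is a covering of the graph on the vertices. Over a vertex class, which is a tree, it is therefore a disjoint union of trees. We call these the legs of the class. They are identified with the legs of its symbol $\tau$, canonically up to~$H_\tau$.

Fix a wire class $\omega$ and a sign~$\varepsilon$. Let $a$ be the number of legs of vertex classes which lie over the $\varepsilon$-end of~$\omega$. Let $b$ be the number of elements of $L(C)\sqcup R(C'')$ which lie over it. Consider the $\varepsilon$-ends of the wires that make up~$\omega$:
\begin{itemize}
\item For a wire of $N$, this end is attached or comes from a unique element of $L(C)\sqcup R(C')$.
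\item For a wire of $N'$, it is attached or comes from a unique element of $L(C')\sqcup R(C'')$.
\item For a wire of $C'$, it is attached or lies in $L(C')\sqcup R(C')$.
\end{itemize}
Add the first two counts and subtract the third. The contributions of $L(C')$ and $R(C')$ cancel, and the attached ends contribute $1$ for each leg. So the Euler characteristic of $\omega$ is
\[
\chi(\omega)=a+b.
\]

If $\omega$ is a tree, then $a+b=1$. Thus each end of $\omega$ is either occupied by exactly one leg, or comes from exactly one element of $L(C)\sqcup R(C'')$, and not both. This is what is required of~$N''$. If $\omega$ is a loop, then $\chi(\omega)\le0$, so $a=b=0$ for both signs. By Remark~\ref{Rem:ties}, no wire of $C$ or $C''$ maps to~$\omega$.
\end{proof}

\begin{Prop}\label{Prop:Q}
There is a tensor category $\cQ$ whose objects are the ties, and in which the diagrams from $C$ to $C'$ form a basis of $\Hom(C,C')$. The composite of two diagrams is zero if their gluing is not transverse. Otherwise it is $N''$, multiplied by a factor $t_a$ for each loop with letter~$a$. The Hom spaces of $\cQ$ are finite-dimensional, and the ties without vertices form a full tensor subcategory equivalent to $\cP(\Sigma,t)$.
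\end{Prop}

\begin{proof}
For three composable diagrams, form one gluing graph using both intermediate ties. Suppose that one of the two first-stage gluings is transverse. By Lemma~\ref{Lem:glue}, its loops are whole components of the large graph. Deleting these loops and contracting the other first-stage classes, which are trees, gives the corresponding second-stage graph. If instead a first-stage gluing is not transverse, then the large graph has a class which is neither bare nor a tree.

It follows that both bracketings vanish if the large graph has such a class. Otherwise both equal the network of its tree classes, multiplied by one factor for each remaining class. So composition is associative.

The identity of $C$ is the diagram $N=C$, and isomorphisms of ties give invertible diagrams in the same way. Disjoint union defines a symmetric monoidal structure whose unit is the empty tie. The network $C$ also defines diagrams $C^*\sqcup C\to\varnothing$ and $\varnothing\to C\sqcup C^*$. In the zigzag composites every class is a path, and the result is the identity. Thus $C^*$ is dual to~$C$. Finite-dimensionality and $\End(\unit)=k$ follow from Lemma~\ref{Lem:finite}.

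Finally, let $V_a$ be the tie with one wire $e$ and $L(V_a)=\{e^-\}$. The ties without vertices are the tensor products of the objects~$V_a^\pm$. For these ties, vertex classes are points, and wire classes are paths or bare cycles. So we recover the usual composition of networks.
\end{proof}

We now attach a tie to every network with a chosen terminal.

\begin{Con}\label{Con:waist}
Let $I$ be a set of free ends of $N$, and write $A^\pm=A^\pm(I)$. Define two subnetworks:
\begin{itemize}
\item $N_\le$ has the vertices in $A^+$, and the wires with an end in~$A^+$.
\item $N_\ge$ has the vertices outside $A^-$, and the wires with an end outside~$A^-$.
\end{itemize}
Their union is $N$. Their intersection $K=K(N,I)$ is the \emph{waist} of $N$ at~$I$.

Let $L(K)$ be the set of ends of $K$ which sit in $A^-$, and $R(K)$ the set of those which sit outside~$A^+$. Then $|L(K)|=w(A^-)=w(A^+)=|R(K)|$. The $L(K)$-cuts of $K$ correspond to the $I$-cuts of $N$ between $A^-$ and~$A^+$, with the same values of~$w$. So $K$ is a tie. The free ends of $N_\le$ are $I\sqcup R(K)$, and those of $N_\ge$ are $L(K)\sqcup I^c$. Note also that $K(N,I^c)=K^*$.
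\end{Con}

The next lemma is the key to compatibility with overlapping boundaries. It requires no injectivity on vertices.

\begin{Lem}\label{Lem:avoid}
Let $C$ be a tie and $m\colon C\to N$ a homomorphism which sends $L(C)$ to free ends. Let $I$ be a set of free ends disjoint from $m(L(C))$. Then no vertex of $C$ maps into $B:=A^-(I)$.
\end{Lem}

\begin{proof}
Let $Z$ be the set of vertices of $C$ which map into~$B$, and suppose that $Z\neq\varnothing$. For a node $p$ of $N$, let $\mu(p)$ be the number of elements of $Z$ over~$p$. For an end~$x$, let $\mu(x)$ be the value at its node. This is also the number of ends over $x$ which are attached to~$Z$.

If $T\subseteq B$ is a non-empty set of vertices, then $w(B\setminus T)>w(B)$. That is, more wires join $T$ to $B\setminus T$ than join $T$ to the complement of~$B$. Sum this over the non-empty sets $T=\{\mu\ge j\}$ with $j\ge1$. We get
\begin{equation}\label{eq:coarea}
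\sum_{e\text{ with both ends in }B}|\mu(e^+)-\mu(e^-)|\ >\ \sum_{e\text{ leaving }B}\mu(\text{the end of $e$ in }B).
\end{equation}

Let $z$ be an end attached to~$Z$, and let $\bar z$ be the other end of its wire. There are three cases:
\begin{enumerate}[\rm(i)]
\item $\bar z$ is attached to~$Z$.
\item $\bar z\in R(C)$.
\item $\bar z$ lies in $L(C)$ or is attached to a vertex outside~$Z$.
\end{enumerate}
There are $r(Z)$ ends of type (ii) and $b(Z)$ of type~(iii). In case (iii) the end $m(\bar z)$ sits outside~$B$, so $z$ lies over a wire leaving~$B$. Hence the right side of~\eqref{eq:coarea} is at least~$b(Z)$.

Over a wire $e$ with both ends in~$B$, only types (i) and (ii) occur. The ends of type (i) come in pairs, one over $e^+$ and one over~$e^-$. Hence the left side is at most $r(Z)$. This contradicts~\eqref{eq:rb}.
\end{proof}

\begin{Def}\label{Def:reduced}
A \emph{diagram on} $(C_1,\ldots,C_r)$ is a diagram $N$ from $C_1\sqcup\cdots\sqcup C_r$ to the empty tie. Write $m_i\colon C_i\to N$ for its structure maps and $I_i=m_i(L(C_i))$. We say that $N$ is \emph{reduced at~$i$} if $m_i$ is an isomorphism of ties from $C_i$ onto $K(N,I_i)$. It is \emph{reduced} if this holds for all~$i$.

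A diagram from $C$ to $C'$ is the same thing as a diagram on $(C,C'^*)$. We call it \emph{ascending} if it is reduced at~$C$, and \emph{descending} if it is reduced at~$C'^*$. Duality exchanges the two notions.
\end{Def}

\begin{Rem}\label{Rem:reduced}
Suppose that $N$ is reduced at~$i$. Then $L(K(N,I_i))=I_i$. So the wires leaving $A^-(I_i)$ are exactly those with an end in~$I_i$, and no wire leaves the set of vertices of $A^-(I_i)$. By Lemma~\ref{Lem:finite}, we get $A^-(I_i)=I_i$ and $N=N_\ge$. Dually, a descending diagram $D$ satisfies $D=D_\le$ with respect to its source, and its waist is its target.
\end{Rem}

\begin{Prop}\label{Prop:factor}
Fix an index $i$. Consider triples $(K,N^\circ,D)$, up to isomorphisms of~$K$, where
\begin{itemize}
\item $K$ is a tie;
\item $N^\circ$ is a diagram on $(C_1,\ldots,K,\ldots,C_r)$, with $K$ in position~$i$, which is reduced at~$i$;
\item $D$ is a descending diagram from $C_i$ to~$K$.
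\end{itemize}
The composite of $N^\circ$ and $D$ is a single diagram~$N$, with coefficient~$1$. This defines a bijection from such triples to the diagrams on $(C_1,\ldots,C_r)$. Moreover $K=K(N,I_i)$, and $K(N,I_j)=K(N^\circ,I_j)$ for $j\ne i$.
\end{Prop}

\begin{proof}
Write $I=I_i$. Start from a triple. Since $K$ embeds in both $D$ and~$N^\circ$, every class of the gluing graph has at most one link. So the composite is the union $N=D\cup_KN^\circ$, with coefficient~$1$.

Let $n$ be the width of~$K$. Let $\beta\subseteq\delta$ be the smallest and the largest cheapest $I$-cut of~$D$, and regard them as sets of nodes of~$N$. By Remark~\ref{Rem:reduced}, the wires of $D$ outside $K$ have both ends in~$\beta$, and the wires of $N^\circ$ outside $K$ have no end in~$\delta$. Consequently
\begin{equation}\label{eq:restrict}
w_N(A)=w_D(A)\ \text{ if }A\subseteq\delta,\qquad
w_N(A)=w_{N^\circ}(A)\ \text{ if }A\cap\beta=\varnothing.
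\end{equation}
In particular $w_N(\beta)=w_N(\delta)=n$.

Let $A$ be an $I$-cut of~$N$. The first formula gives $w(A\cap\beta)\ge n$, with equality only if $A\supseteq\beta$. Apply the second formula to the complement of $A\cup\beta$. Since $N^\circ$ is reduced at~$i$, it gives $w(A\cup\beta)\ge n$, with equality only if $A\subseteq\delta$. Now~\eqref{eq:sub} shows that $w(A)\ge n$, with equality only if $\beta\subseteq A\subseteq\delta$. Thus $A^-(I)=\beta$ and $A^+(I)=\delta$ in~$N$. Therefore $D=N_\le$, $N^\circ=N_\ge$ and $K=K(N,I)$, and the triple is determined by~$N$.

Next let $A$ be an $I_j$-cut of $N$ with $j\neq i$. Then $\beta\setminus A$ is an $I$-cut, so $w(\beta\setminus A)\ge w(\beta)$, with equality only if $A\cap\beta=\varnothing$. By~\eqref{eq:posi}, we have $w(A\setminus\beta)<w(A)$ unless $A\cap\beta=\varnothing$. So the cheapest $I_j$-cuts of $N$ avoid~$\beta$. By~\eqref{eq:restrict} they coincide with those of~$N^\circ$. Hence the two waists at $I_j$ agree.

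It remains to prove surjectivity. Given $N$, put $K=K(N,I)$, $D=N_\le$ and $N^\circ=N_\ge$. Lemma~\ref{Lem:avoid}, applied to~$I$, shows that the vertices of $C_j$ map outside $A^-(I)$ for $j\ne i$. Applied to~$I^c$, it shows that the vertices of $C_i$ map into~$A^+(I)$. Every wire of a tie $C$ has an end which is attached or lies in~$L(C)$. So $m_j$ lands in $N^\circ$ and $m_i$ lands in~$D$. Thus $N^\circ$ and $D$ are diagrams with union~$N$.

The $I$-cuts of $D$ are the $I$-cuts of $N$ contained in~$A^+(I)$. The $L(K)$-cuts of $N^\circ$ correspond to the $I$-cuts of $N$ containing~$A^-(I)$. In both cases the values of $w$ are unchanged, so both waists equal~$K$. Hence $D$ is descending and $N^\circ$ is reduced at~$i$.
\end{proof}

\begin{Cor}\label{Cor:factor}
\begin{enumerate}[\rm(a)]
\item Every diagram from $C$ to $C'$ is a descending diagram $C\to K$ followed by an ascending one $K\to C'$, where $K$ is its waist.
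\item Every diagram on $(C_1,\ldots,C_r)$ is the composite of descending diagrams $C_i\to K_i$ with a reduced diagram on $(K_1,\ldots,K_r)$, where the $K_i$ are its waists.
\end{enumerate}
In both cases the factorization is unique up to isomorphisms of the intermediate ties, and every such composite is a diagram with coefficient~$1$.
\end{Cor}

\begin{proof}
For (a), apply Proposition~\ref{Prop:factor} at the source. For (b), apply it at $i=1,\ldots,r$ in turn. By its last assertion, each step neither creates nor destroys reducedness at the other indices.
\end{proof}

\begin{Lem}\label{Lem:height}
A descending diagram $D$ from $C$ to $K$ either comes from an isomorphism of ties or satisfies $h(K)<h(C)$.
\end{Lem}

\begin{proof}
Let $n$ be the width of $C$, and let $I$ be the image of~$L(C)$. The width of $K$ is at most $w(I)\le n$. Suppose that it equals~$n$. Then $A^-(I)=I$ and no wire joins two ends in~$I$, so $D=D_\ge$. As $D=D_\le$ as well, we have $D=K$. We thus have a homomorphism $m\colon C\to K$ which maps $L(C)$ bijectively to~$L(K)$.

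Define $\mu$ on the nodes of $K$ as follows. It is $1$ on $L(K)$ and $0$ on $R(K)$, and at a vertex it is the number of vertices of $C$ over it. For an end $x$ of~$K$, the value $\mu(x)$ counts the ends of $C$ over $x$ which are not in~$R(C)$. So $|\mu(e^+)-\mu(e^-)|$ is at most the number of elements of $R(C)$ over the wire~$e$. Summing over $e$ gives
\[
\sum_{j\ge1}w_K(\{\mu\ge j\})=\sum_e|\mu(e^+)-\mu(e^-)|\le n.
\]
The first term is at least~$n$, because $K$ is a tie. Hence no wire leaves $\{\mu\ge2\}$, and this set of vertices is empty by Lemma~\ref{Lem:finite}.

So $m$ is injective on vertices, and $h(K)\le h(C)$. In case of equality, $m$ is bijective on vertices. It is then surjective on wires by Remark~\ref{Rem:ties}. Since $C$ and $K$ have equally many ends, $m$ is an isomorphism.
\end{proof}

\section{The Embedding Theorems}\label{sec:embedding}

\begin{Not}
Let $\cT$ be the idempotent completion of the additive envelope of~$\cQ$, and let $\cK=K^b(\cT)$. This is a rigid tensor-triangulated category, and it is idempotent complete by~\cite{BSch}. We identify $\cK$ with the category of perfect complexes of presheaves on~$\cQ$. Here a presheaf is a $k$-linear functor from $\cQ^{\mathrm{op}}$ to vector spaces.

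For a height $h$, let $\cT_{<h}\subset\cT$ consist of the summands of sums of ties of height less than~$h$, and put $\cK_{<h}=K^b(\cT_{<h})$. Let $\cJ_h$ be the ideal of morphisms which factor through~$\cT_{<h}$. We write $\Aut(K)$ for the finite group of automorphisms of a tie~$K$.
\end{Not}

\begin{Lem}\label{Lem:ideal}
The ideal $\cJ_h(C,C')$ is spanned by the diagrams whose waist has height less than~$h$.
\end{Lem}

\begin{proof}
Such diagrams lie in $\cJ_h$ by Corollary~\ref{Cor:factor}. Conversely, consider diagrams $f\colon C\to K$ and $g\colon K\to C'$. We show by induction on $h(K)$ that $gf$ is a combination of diagrams whose waists have height at most~$h(K)$. If $f$ is descending and $g$ is ascending, then $gf$ has waist~$K$. Otherwise one of them factors through a tie of smaller height, by Corollary~\ref{Cor:factor} and Lemma~\ref{Lem:height} or its dual. The induction hypothesis then applies.
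\end{proof}

\begin{Con}\label{Con:nabla}
For a tie $K$, define the presheaf
\[
\nabla_K=\Hom(-,K)/\cJ_{h(K)}(-,K).
\]
By Lemmas~\ref{Lem:height} and~\ref{Lem:ideal}, the descending diagrams from $C$ to $K$ form a basis of~$\nabla_K(C)$.

Let $\Asc(K',K)$ be the set of ascending diagrams from $K'$ to~$K$. The ideals $\cJ_h$ give a finite filtration of $\cJ_{h(K)}(-,K)$. By Corollary~\ref{Cor:factor}\,(a), its subquotients are finite sums of presheaves
\[
k[\Asc(K',K)]\otimes_{k[\Aut(K')]}\nabla_{K'},\qquad h(K')<h(K).
\]
In characteristic zero, these are summands of finite sums of copies of~$\nabla_{K'}$. By induction on the height, $\nabla_K$ is perfect, and the cone of $K\to\nabla_K$ lies in~$\cK_{<h(K)}$.

Put $\Delta_K=(\nabla_{K^*})^*\in\cK$. It comes with a morphism $\Delta_K\to K$ whose cone lies in~$\cK_{<h(K)}$. For every tie $C$ we have
\begin{equation}\label{eq:hom-ties}
\begin{aligned}
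\Hom^\bullet(C,\nabla_K)&=\Hom(C,K)/\cJ_{h(K)}(C,K),\\
\Hom^\bullet(\Delta_K,C)&=\Hom(K,C)/\cJ_{h(K)}(K,C),
\end{aligned}
\end{equation}
both concentrated in degree zero. They have as bases the descending and the ascending diagrams, respectively. Both vanish if $h(C)<h(K)$.
\end{Con}

\begin{Lem}\label{Lem:orth}
The space $\Hom^\bullet(\Delta_K,\nabla_{K'})$ is concentrated in degree zero. It has the isomorphisms of ties $K\to K'$ as a basis.
\end{Lem}

\begin{proof}
If $h(K)>h(K')$, then $\nabla_{K'}\in\cK_{<h(K)}$ and the space vanishes by~\eqref{eq:hom-ties}. The case $h(K)<h(K')$ is dual. If the heights are equal, we may replace $\Delta_K$ by~$K$, and we conclude by~\eqref{eq:hom-ties} and Lemma~\ref{Lem:height}.
\end{proof}

Factorization at several terminals gives the following extension. We shall need it for $r=3$.

\begin{Prop}\label{Prop:vanish}
For all ties $C_1,\ldots,C_r$, the space
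\[
\Hom^\bullet(\Delta_{C_1}\otimes\cdots\otimes\Delta_{C_r},\unit)
\]
is concentrated in degree zero.
\end{Prop}

\begin{proof}
Let $F$ be the presheaf in $r$ variables given by
\[
F(X_1,\ldots,X_r)=\Hom(X_1\otimes\cdots\otimes X_r,\unit).
\]
Any such presheaf can be evaluated on a tuple of complexes by taking a total complex, and this operation is exact in the presheaf. We must compute the cohomology of $F(\Delta_{C_1},\ldots,\Delta_{C_r})$.

Order the isomorphism classes of $r$-tuples of ties as follows: $\mathbf K'\le\mathbf K$ if, for each~$i$, either $K'_i\cong K_i$ or $h(K'_i)<h(K_i)$. Each tuple has finitely many predecessors. So we can enumerate the tuples compatibly with this order, as $\mathbf K^1,\mathbf K^2,\ldots$. Let $F_n$ be the span of the diagrams whose tuple of waists is among the first~$n$, and put $F_0=0$.

We claim that $F_n$ is a subpresheaf. Assume this for $F_{n-1}$, and let $\rho$ be a reduced diagram on $\mathbf K=\mathbf K^n$. Consider $\rho\circ(f_1\otimes\cdots\otimes f_r)$ for diagrams $f_i\colon X_i\to K_i$. If all $f_i$ are descending, it lies in~$F_n$. Otherwise some $f_i$ factors through a tie $K'$ of smaller height. By Lemma~\ref{Lem:height}, all of $F(K_1,\ldots,K',\ldots,K_r)$ lies in~$F_{n-1}$, so our composite lies in~$F_{n-1}$. In view of Corollary~\ref{Cor:factor}\,(b), this proves the claim.

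Write $\Red(\mathbf K)$ for the set of reduced diagrams on~$\mathbf K$, and put $\Aut(\mathbf K)=\prod_i\Aut(K_i)$. The preceding argument also gives a morphism of presheaves
\[
k[\Red(\mathbf K)]\otimes_{k[\Aut(\mathbf K)]}\bigl(\nabla_{K_1}\boxtimes\cdots\boxtimes\nabla_{K_r}\bigr)\longrightarrow F_n/F_{n-1}.
\]
It is a bijection on bases, by Corollary~\ref{Cor:factor}\,(b).

The complex $\nabla_{K_i}(\Delta_{C_i})$ computes $\Hom^\bullet(\Delta_{C_i},\nabla_{K_i})$, which lies in degree zero by Lemma~\ref{Lem:orth}. Coinvariants of finite groups are exact in characteristic zero. By the K\"unneth formula, each $(F_n/F_{n-1})(\Delta_{C_1},\ldots,\Delta_{C_r})$ has cohomology only in degree zero. The complexes $\Delta_{C_i}$ involve finitely many ties, so only finitely many $n$ contribute. The result follows.
\end{proof}

\begin{Thm}\label{Thm:main}
Let $\Sigma$ be a positive signature and let $t=(t_a)$ be any family of scalars. Then $\cK$ has a bounded t-structure whose heart $\cD(\Sigma,t)$ has the following properties.
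\begin{enumerate}[\rm(a)]
\item It is closed under tensor products and duals, and it is pretannakian.
\item It contains $\cQ$, and hence $\cP(\Sigma,t)$, as a full tensor subcategory.
\item Its simple objects are indexed by pairs consisting of an isomorphism class of ties $K$ and an irreducible representation of~$\Aut(K)$.
\end{enumerate}
\end{Thm}

\begin{proof}
For each pair $\lambda$ as in (c), choose a corresponding primitive idempotent $e_\lambda\in k[\Aut(K)]$, and put $h(\lambda)=h(K)$. The group $\Aut(K)$ acts compatibly on $\Delta_K\to K\to\nabla_K$. Let $\Delta_\lambda\to\nabla_\lambda$ be the summand cut out by~$e_\lambda$. Its cone lies in~$\cK_{<h(\lambda)}$. The objects $\Delta_K$ and $\nabla_K$ are finite sums of such summands.

By Lemma~\ref{Lem:orth}, the space $\Hom^\bullet(\Delta_\lambda,\nabla_\mu)$ is $k$ if $\lambda=\mu$ and zero otherwise. If $h(\lambda)\le h(\mu)$, then~\eqref{eq:hom-ties} gives
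\[
\Hom^\bullet(\nabla_\lambda,\nabla_\mu)=\Hom^\bullet(\Delta_\lambda,\nabla_\mu).
\]
In particular, a summand of a finite sum of objects $\nabla_\lambda$ of one height is again such a sum. The filtration by the ideals $\cJ_h$ therefore shows that $\cK_{<h}$ is generated, as a triangulated category, by the $\nabla_\lambda$ with $h(\lambda)<h$.

Enumerate the pairs $\lambda$ by non-decreasing height. The hypotheses of Proposition~\ref{Prop:Bez} now hold. It gives a bounded t-structure whose heart has finite length, and it proves~(c). By~\eqref{eq:hom-ties}, every tie lies in the heart. This proves~(b), once we know that the heart is a tensor category.

Since $(\Delta_K)^*=\nabla_{K^*}$, duality exchanges $\cK^{\le0}$ and~$\cK^{\ge0}$. Below, $\Delta$, $\Delta'$ and $\nabla$ stand for arbitrary objects of the forms $\Delta_K$, $\Delta_{K'}$ and~$\nabla_{K''}$. Proposition~\ref{Prop:vanish} with $r=3$ gives
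\[
\Hom^n(\Delta',\Delta^*\otimes\nabla)=\Hom^n(\Delta'\otimes\Delta\otimes\nabla^*,\unit)=0\qquad\text{for }n\ne0.
\]
Hence $\Delta^*\otimes\nabla\in\cK^{\ge0}$. Let $X,Y\in\cK^{\le0}$. For $n<0$ we get
\[
\Hom^n(\Delta,X^*\otimes\nabla)=\Hom^n(X,\Delta^*\otimes\nabla)=0,
\]
so $X^*\otimes\nabla\in\cK^{\ge0}$. Therefore
\[
\Hom^n(X\otimes Y,\nabla)=\Hom^n(Y,X^*\otimes\nabla)=0\qquad\text{for }n<0.
\]
This says that $X\otimes Y\in\cK^{\le0}$. By duality, $\cK^{\ge0}$ is closed under tensor products too.

So the heart is a rigid symmetric monoidal subcategory of~$\cK$. It is abelian, with objects of finite length, finite-dimensional Hom spaces and $\End(\unit)=k$. This proves~(a).
\end{proof}

We can now prove Theorem~\ref{Thm:intro-general}, with a slightly stronger converse.

\begin{Cor}\label{Cor:iff}
For a signature $\Sigma$, consider the following statements.
\begin{enumerate}[\rm(i)]
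\item $\Sigma$ is positive.
\item No non-empty network is without free ends.
\item For every $t=(t_a)$, there is a generic model with $\dim V_a=t_a$ in a pretannakian category.
\item There is a model in a pretannakian category in which the open networks with any given ordered free ends are linearly independent.
\end{enumerate}
Then {\rm(i)}$\Leftrightarrow${\rm(ii)}$\Rightarrow${\rm(iii)}$\Rightarrow${\rm(iv)}. If every symbol has at least two legs, all four are equivalent.
\end{Cor}

\begin{proof}
Lemma~\ref{Lem:finite} gives (i)$\Rightarrow$(ii). If (i) fails, Gordan's theorem of the alternative gives integers $n_\tau\ge0$, not all zero, with the following property: among $n_\tau$ copies of each symbol~$\tau$, every letter has as many positive legs as negative ones. Joining these legs in pairs contradicts~(ii). Theorem~\ref{Thm:main} and Remark~\ref{Rem:free} give (i)$\Rightarrow$(iii), and (iii)$\Rightarrow$(iv) is clear.

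Suppose that all symbols have at least two legs and that (ii) fails. Take a connected non-empty network without free ends. It contains a cycle. Cutting a wire on this cycle gives a connected network which defines an endomorphism of some~$V_a$. Its powers are connected and pairwise non-isomorphic. Under (iv) they would be linearly independent in the finite-dimensional space $\End(V_a)$, which is impossible.
\end{proof}

This specializes to Theorem~\ref{Thm:intro-forms}:

\begin{Cor}\label{Cor:forms}
Let $\Sigma_d$ have one letter and one symbol, with $d\ge1$ positive legs and the full symmetric group. Then the model $(V,f)$ in $\cD(\Sigma_d,t)$ has the basis of invariants described in Theorem~\ref{Thm:intro-forms}.
\end{Cor}

\begin{proof}
The signature is positive. All attached ends are positive, so no wire joins two vertices. Every connected network is therefore a single wire, or a single vertex with $d$ wires. Disjoint unions of these give the stated basis.
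\end{proof}

\section{Examples}\label{sec:examples}

We first explain why a new object is unavoidable in even degree.

\begin{Prop}\label{Prop:degenerate}
Let $(V,f)$ be a generic model of $\Sigma_{2e}$ in any pretannakian category. Then the catalecticant $\Sym^eV\to(\Sym^eV)^*$ is neither a monomorphism nor an epimorphism.
\end{Prop}

\begin{proof}
This morphism is its own transpose. So it is a monomorphism if and only if it is an epimorphism, and in that case it is invertible. Genericity gives $\Sym^eV\ne0$. The inverse would thus yield a non-zero morphism $V^{*\otimes e}\to V^{\otimes e}$. There is no network with these free ends.
\end{proof}

\begin{Rem}\label{Rem:simple}
Suppose that every descending diagram out of $K$ or $K^*$ is an isomorphism. Then $\Delta_K=K=\nabla_K$ by Construction~\ref{Con:nabla}. By Proposition~\ref{Prop:Bez}, the primitive idempotents of $k[\Aut(K)]$ cut out simple summands of~$K$.
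\end{Rem}

\begin{proof}[Proof of Theorem~\ref{Thm:intro-examples}]
We work in $\cD(\Sigma_d,t)$ with $d\ge3$. Let $D$ be a descending diagram, and let $I$ be the set of free ends coming from its source. Since $D=D_\le$, every vertex of $D$ lies in a cheapest $I$-cut, and every component of $D$ meets~$I$.

(a) Suppose that the source is $V$, $V^*$ or $T:=V\otimes V^*$. A component with a vertex has only negative free ends, so it contains exactly one element of~$I$. Including its vertex in a cut then costs $d-1\ge2$ wires, while excluding it costs one. So $D$ has no vertices. The only descending diagram out of these three ties which is not an isomorphism is therefore the evaluation $T\to\unit$. Remark~\ref{Rem:simple} shows that $V$ is simple.

(b) The infinitesimal stabilizer is the kernel of the morphism $\psi\colon T\to V^{*\otimes d}$ given on elements by
\[
\psi(v\otimes\varphi)(x_1,\ldots,x_d)=\sum_{i=1}^d\varphi(x_i)\,f(x_1,\ldots,x_{i-1},v,x_{i+1},\ldots,x_d).
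\]
Suppose that this kernel has a simple subobject. By Proposition~\ref{Prop:Bez}, there is then a non-zero morphism $u\colon\Delta_K\to T$ with $\psi u=0$, for some tie~$K$. By~\eqref{eq:hom-ties} and the dual of what we showed in~(a), there are only two possibilities.

If $K=\varnothing$, then $u$ is a non-zero multiple of the coevaluation, and $\psi u$ is the same multiple of $d\cdot f\neq0$. If $K\cong T$, then $u$ is a non-zero multiple of the canonical morphism $\Delta_T\to T$. Since $d-1\ge2$, the $d$ distinct diagrams in the formula for $\psi$ are ascending. So $\psi u\ne0$ by~\eqref{eq:hom-ties}. Both cases are impossible.

(c) Let $d=2e$. Let $W$ be the tie with one vertex, $e$ free ends in $L(W)$ and $e$ in~$R(W)$. Then $W\cong W^*$ and $\Aut(W)=S_e\times S_e$. A descending diagram out of $W$ consists of the component containing the image of its vertex, so it is an isomorphism. By Remark~\ref{Rem:simple}, the summand $W_0$ of $W$ cut out by the averaging idempotent is simple. It is self-dual.

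The morphism $V^{\otimes e}\to V^{*\otimes e}$ defined by $f$ factors through~$W$. The first factor is invariant under permutations of $R(W)$, and the second under permutations of~$L(W)$. So the morphism factors through~$W_0$. It is non-zero, hence its image is~$W_0$. Finally, the trace of an automorphism of $W$ is a gluing in which the vertex class has a cycle, so it is zero. Therefore $\dim W_0=0$.
\end{proof}

\begin{Exa}
Take one letter and one symbol for a multiplication $A\otimes A\to A$, with no symmetry. Each vertex has one outgoing wire. So a connected network is either a planar binary tree, or an oriented cycle with binary trees feeding into it. These are the polynomial operations of a non-associative algebra and the traces of its multiplication operators. Theorem~\ref{Thm:main} gives an algebra of any dimension, in a pretannakian category, whose invariants are freely generated by them.

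Here the Killing form is a tie: two vertices on a cycle, with one free end on each side. It is symmetric, and there is no network with two inputs~$A^*$. As in Proposition~\ref{Prop:degenerate}, the Killing form is degenerate in every generic model in a pretannakian category.
\end{Exa}

\begin{Rem}
The category of ties and Corollary~\ref{Cor:factor} make sense over any commutative ring. Characteristic zero enters only through the semisimplicity of the group algebras $k[\Aut(K)]$. We do not know whether Theorem~\ref{Thm:intro-general} holds in characteristic~$p$, for dimensions in~$\mathbb F_p$.
\end{Rem}

\end{document}
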